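\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm,right=3cm,top=2.5cm,bottom=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremA}{Theorem A}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\fm}{\mathfrak{m}}

\title{The convex bodies with a given covariogram}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that two convex bodies in $\R^n$ have the same covariogram if and only if one arises from the other by reflecting a direct summand and translating. This describes all solutions of Matheron's covariogram problem, in every dimension and without regularity assumptions. In particular, the covariogram determines every directly indecomposable convex body, and thus every body with positive affine surface area.

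The proof uses two measures, which play the role of the first two coefficients of a local Steiner formula for the Fourier transform of the body.
\end{abstract}

\section{Introduction and Results}

\subsection{Introduction}

The \emph{covariogram} of a convex body $K$ in $\R^n$ is the function
\[
g_K(x)=\vol_n\big(K\cap(K+x)\big).
\]
It does not change when $K$ is translated or replaced by $-K$. We call $K$ \emph{determined} if no other convex bodies have the covariogram $g_K$. The question which bodies are determined goes back to Matheron \cite{M2}. Since $\widehat{g_K}=|\widehat{1_K}|^2$, it is the phase retrieval problem for convex bodies. It also arises in stereology, probability and crystallography, see the survey \cite{B4}.

Averkov and Bianchi \cite{AB} proved that planar convex bodies are determined. In $\R^3$ this was shown by Bianchi \cite{B2} for polytopes, and recently by Liu, Lu, Sun and Yang \cite{LLSY} in general. In every dimension, two sufficiently smooth bodies with positive curvature and equal covariograms agree up to translation and reflection \cite{B3}. On the other hand, for sets in complementary subspaces,
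\begin{equation}\label{example}
g_{K_1\oplus K_2}=g_{K_1\oplus(-K_2)},
\end{equation}
and Bianchi \cite{B1} obtained in this way bodies that are not determined, for all $n\ge4$. He points out in \cite{B3} that all known examples are of this kind. Whether there are others has remained open. We show that there are none.

Our approach has a parallel in the local Steiner formula of Tatarko and Werner \cite{TW}. They expand a nonlinear boundary functional, the $L_p$ affine surface area of $K+tB_2^n$, in the thickness $t$ of the parallel layer, and they keep the coefficients as measures on the sphere. We expand $|\widehat{1_K}|^2$ at wavelength $t$. The coefficient of order $t$ leads to the surface area measure, and the coefficient of order $t^2$ to a measure coming from a ridge of $K$. The covariogram mixes the contributions of opposite normals, and we separate them by counting complex zeros.

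The link between phase retrieval and the factorization of entire functions is classical \cite{BN,SH}. For smooth bodies, Kobayashi \cite{Ko} described the zeros of $\widehat{1_K}$ by the curvatures at opposite points, and Bianchi \cite{B3} brought this description to the covariogram problem. Sections \ref{coeff} and \ref{zeros} provide a substitute that needs no smoothness.

\subsection{Results}

We write $K=K_1\oplus K_2$ if $K=K_1+K_2$, where $K_1$ and $K_2$ are compact convex sets in complementary subspaces. A summand may be a point. If this happens in every such representation, $K$ is \emph{directly indecomposable}.

\begin{theoremA}
Let $K$ and $L$ be convex bodies in $\R^n$. Then $g_K=g_L$ if and only if there is a decomposition $K=K_1\oplus K_2$ such that $L$ is a translate of $K_1\oplus(-K_2)$.
\end{theoremA}

\begin{cor}\label{C1}
Let $K=K_1\oplus\dots\oplus K_r$ with directly indecomposable summands. The convex bodies with covariogram $g_K$ are the translates of the bodies $(\pm K_1)\oplus\dots\oplus(\pm K_r)$. Thus $K$ is determined if and only if at most one $K_i$ fails to be centrally symmetric.
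\end{cor}

A single boundary point can therefore guarantee uniqueness.

\begin{cor}\label{C2}
A convex body that has an extreme point with only one outer unit normal is determined. This applies to all bodies with positive affine surface area and to all parallel bodies $K+tB_2^n$, $t>0$.
\end{cor}

The results of \cite{AB,LLSY} are the cases $n=2,3$ of Theorem A. We do not use them.

\section{Background}

\subsection{Background from convex geometry}\label{backconvex}

Our reference is \cite{S}. We denote by $h_K$ the support function, by $w_K(u)=h_K(u)+h_K(-u)$ the width, and by $K^u$ the face with outer normal $u$. Lebesgue measure is written $|\cdot|$. The surface area measure $S_K$ has centroid $0$ and determines $K$ up to translation. We put $\sigma_K=S_K-S_{-K}$. The covariogram determines the volume, the body $K-K$ and the surface area \cite{M1}. We need the following theorem of Larman \cite{La}, see also \cite{CD}.

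\begin{itemize}
\item[(L)] The union of the relative boundaries of the proper faces of $K$ of positive dimension has $\mathcal H^{n-1}$-measure zero.
\end{itemize}

Write $\R^n=\R^m\times\R$ and $v(p)=(p,-1)$ for $p\in\R^m$. The \emph{lower function} of $K$ is $\phi(y)=\min\{s:(y,s)\in K\}$, defined on the projection $D$ of $K$ to $\R^m$. Its Legendre transform is $\phi^*(p)=h_K(v(p))$. We put
\[
d_p(y)=\phi(y)+\phi^*(p)-\ip{y}{p}\ge0 .
\]
Let $\mu_K$ be the image of Lebesgue measure on $D$ under $\nabla\phi$. In the coordinate $p$, this is the measure $|u_n|\,dS_K(u)$ on the open lower hemisphere.

\subsection{Background from complex analysis}

We put $\widehat{1_K}(\zeta)=\int_Ke^{-i\ip{x}{\zeta}}dx$ for $\zeta\in\C^n$, and $\check f(\zeta)=f(-\zeta)$. Zeros are counted with multiplicity.

\begin{itemize}
\item[(C1)] Let $F$ be entire of order at most $1$, with $F(0)\ne0$. Every nonnegative divisor bounded by that of $F$ is the divisor of an entire function of order at most $1$ (Lelong and Stoll, see \cite[Chapter 3]{LG}). An entire quotient of two functions of order at most $1$, or of exponential type, is again of that kind.
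\item[(C2)] Let $f_k$ be (pluri)subharmonic on a domain and locally uniformly bounded above. Either $f_k\to-\infty$ locally uniformly, or a subsequence converges in $L^1_{\rm loc}$ to a (pluri)subharmonic $f$. Along it, $\limsup f_k(\zeta_k)\le f(\zeta)$ whenever $\zeta_k\to\zeta$ \cite[Theorem 4.1.9]{H}.
\end{itemize}

The letters $c,C$ denote positive constants whose values may change.

\section{Bodies with equal covariograms}\label{structure}

From now on $g_K=g_L$ and $n\ge2$. We state the three theorems on which Theorem A rests. They are proved in Section \ref{proofs}.

\subsection{The general case}

In Section \ref{factor} we construct compact convex sets $X,Y$ with
\begin{equation}\label{XY}
K=X+Y,\qquad L=X-Y.
\end{equation}
The statements below refer to these sets and to the subspaces $E=\{w_Y=0\}$ and $E'=\{w_X=0\}$. Clearly $E\cap E'=\{0\}$. After a linear map and translations of $K$ and $L$ we may assume that $E\perp E'$ and $0\in Y$. Then $Y$ spans $V=E^\perp$.

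\begin{theorem}\label{T1}
We have $S_K=S_{-L}$ outside $E$, and $S_K=S_L$ outside $E'$. In particular, the four measures $S_{\pm K}$, $S_{\pm L}$ agree outside $E\cup E'$.
\end{theorem}

For the next two theorems let $2\le\dim E\le n-2$. Let $\pi$ be the orthogonal projection onto $E$, and put
\[
Z=\pi K=\pi L,\qquad K(x)=\{x'\in V:x+x'\in K\},\qquad M=(K-K)\cap V .
\]
For all $x\in Z$, the sections $K(x)=X(x)+Y$ and $L(x)=X(x)-Y$ are convex bodies in $V$.

\begin{theorem}\label{T2}
For $S_K$-almost every $u\notin E$ we have $\pi K^u=\pi K^{-u}$. The map $x\mapsto K(x)$ is Lipschitz on $Z$, and for every $x\in Z$,
\begin{equation}\label{width}
w_{K(x)}=h_M\quad\text{on the support of }S_{K(x)} .
\end{equation}
The same holds for $L$.
\end{theorem}

For $u'\in V$ we have $h_M(u')=\min_{e\in E}w_K(u'+e)$. Let $\ell(u')$ be the minimizer of least norm. The map $\ell$ is Borel and odd, $|\ell(u')|\le C|u'|$, and it is the same for $K$ and $L$. With $u=u'+\ell(u')$ put
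\begin{equation}\label{gamma}
\gamma_\pm(x,u')=h_K(\pm u)\mp\ip{x}{\ell(u')}-h_{K(x)}(\pm u')\ge0 .
\end{equation}
These functions are convex in $x$, and $\gamma_++\gamma_-=h_M-w_{K(x)}$. By \eqref{width} they vanish on the supports of $S_{\pm K(x)}$.

\subsection{Local version on the ridge}

The boundaries of the sections over $\partial Z$ form a ridge of $K$. Let $\nu(x)$ be the outer unit normal of $Z$ in $E$, and let $dx$ denote the surface measure on $\partial Z$.

\begin{theorem}\label{T3}
As a measure on the product of the unit spheres of $E$ and $V$,
\[
\int_{\partial Z}\delta_{\nu(x)}\otimes\big(\sigma_{K(x)}+\sigma_{L(x)}\big)\,dx=0 .
\]
\end{theorem}

\section{Properties of the coefficients}\label{coeff}

Let $K$ be any convex body, with lower function $\phi$. For $\tau>0$ and a bounded Borel function $\omega$ on $D$ with values in a separable Hilbert space, define
\[
I_K[\omega](\tau,p)=\Big(\frac{\tau}{2\pi}\Big)^{m/2}\int_D\omega(y)e^{i\tau d_p(y)}dy,\qquad
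W_K(\tau,p)=\tau^{m/2}\,|\{d_p\le1/\tau\}| .
\]
Put $I_K=I_K[1]$. Integration in the last variable gives, with $v=v(p)$,
\begin{equation}\label{ends}
-i\tau\Big(\frac{\tau}{2\pi}\Big)^{m/2}e^{i\tau h_K(v)}\,\widehat{1_K}(\tau v)
=I_K(\tau,p)-e^{i\tau w_K(v)}\,\overline{I_{-K}(\tau,p)} .
\end{equation}

\begin{lemma}\label{basic}
\emph{(i)} We have $\|I_K[\omega](\tau,\cdot)\|_2=\|\omega\|_2$. As $\tau\to\infty$, the measure $|I_K[\omega]|^2dp$ converges weakly to the image of $|\omega|^2dy$ under $\nabla\phi$.

\emph{(ii)} Let $y(p)$ be the centroid of the probability density proportional to $e^{-\tau d_p}$ on $D$. Then $d_p(y(p))\le m/\tau$, and $\int_{\{y(p)\in D'\}}W_K^2\,dp\le C_m|D'|$ for Borel sets $D'\subset D$.
\end{lemma}

\begin{proof}
Extend $\omega$ by zero. Plancherel's theorem gives, for $h\in\R^m$,
\begin{equation}\label{char}
\int e^{i\ip{p}{h}}|I_K[\omega]|^2dp=\int\big\langle\omega(y+h/\tau),\omega(y)\big\rangle\,e^{i\tau(\phi(y+h/\tau)-\phi(y))}dy ,
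\end{equation}
and (i) follows from L\'evy's continuity theorem. In (ii), the mean of the convex function $\tau d_p$ is at most $m$, so Jensen's inequality gives the first claim. The map $y(p)$ is the gradient of a strictly convex function, with Jacobian $\tau^m\det\operatorname{Cov}$. The density is at most $e/|\{d_p\le1/\tau\}|$. Hence the Jacobian is at least $c_mW_K^2$.
\end{proof}

The next lemma shows that the coefficients in \eqref{ends} come from small caps and vary slowly. Its covering is a variant of the cap covering of \cite{ELR}. The basic case is $\Phi=\phi$, $\chi=0$, $\omega=1$.

\begin{lemma}\label{local}
Let $\Phi$ be the lower function of a second body and let $\chi:\R^m\to\R$ be convex. Assume that $\gamma=\Phi^*-\phi^*-\chi$ is nonnegative and vanishes $\mu_K$-almost everywhere. Let $0\le\gamma_0\le\gamma$ be Borel, let $|\omega|\le1$, and put $\mathcal I(\tau)=e^{i\tau\gamma_0}I_K[\omega](\tau,\cdot)$. Fix $\tau>0$, $H\ge2$, $b\ge1$ and $\eps\ge0$, and suppose that
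\begin{equation}\label{amp}
\int_{J\cap(J-h)}|\omega(y+h)-\omega(y)|\,dy\le\eps|J|+b\sqrt{|h||J|}
\end{equation}
for every segment $J$ in one of the sets $\{d_p\le H/\tau\}$ and all $h$ parallel to $J$. Put $\eta^2=\eps+bH^{-1/2}$.

\emph{(i)} $\mathcal I(\tau)$ is within $L^2$-distance $C\eta$ of a function that is bounded by $H^mW_K(\tau,\cdot)$ and vanishes where $\gamma>H/\tau$.

\emph{(ii)} $\|\mathcal I(\tau')-\mathcal I(\tau)\|_2\le C(\eta+H|\tau'/\tau-1|)$ if $|\tau'/\tau-1|\le1/2$.

\noindent Here $C$ depends only on $m$ and on the volume of the domain of $\Phi$.
\end{lemma}

For $\omega=1$ we may optimize in $H$. This gives, for all $\tau,\tau'>0$,
\begin{equation}\label{slow}
\|\mathcal I(\tau')-\mathcal I(\tau)\|_2\le C|\tau'/\tau-1|^{1/5}.
\end{equation}

\begin{proof}
Multiplying $\phi$ and $\Phi$ by $\tau/H$ and rescaling $p$, we may assume $\tau=H$. Let $d^\Phi_p$ be the function $d_p$ for $\Phi$, let $y_p$ be one of its zeros, and put $\Sigma_p=\{d_p^\Phi\le1\}$ and $\|\cdot\|_p=4w_{\Sigma_p}$. If $\|q-p\|_p\le1$, convexity gives $|\ip{y-y_p}{q-p}|\le\frac14\max\{1,d^\Phi_p(y)\}$. Hence
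\[
\{d_p^\Phi\le\tfrac12\}\subset\Sigma_q\subset\{d_p^\Phi\le\tfrac43\},\qquad \partial\Phi^*(q)\subset\Sigma_p .
\]
So these norms form a slowly varying metric. By \cite[Theorem 1.4.10]{H} there is a covering of $\R^m$ by sets $U_j=\{\|q-p_j\|_{p_j}<1\}$ with bounded overlap, and a subordinate smooth partition of unity whose derivatives are bounded with respect to $\|\cdot\|_{p_j}$. Normalizing it, we get such functions $\psi_j\ge0$ with $\sum\psi_j^2=1$. John's theorem gives $|U_j||\Sigma_{p_j}|\ge c$. Therefore, by Lemma \ref{basic}(ii),
\begin{equation}\label{pack}
\sum_j|\Sigma_{p_j}|\le C\int|\Sigma_p|^2dp\le C .
\end{equation}

Let $q=\nabla\phi(y)\in U_j$ with $\gamma(q)=0$, and let $y'\in\partial\chi(q)$. Then $y+y'\in\partial\Phi^*(q)$. For $p\in U_j$ we obtain
\begin{equation}\label{supp}
d_p(y)+\gamma(p)\le\Phi^*(p)-\Phi^*(q)-\ip{y+y'}{p-q}\le1 .
\end{equation}
Thus $y$ lies in the convex set $\Sigma'_j=\{d_{p_j}+\gamma(p_j)\le1\}$. Also, $\Phi^*\ge\phi^*+\chi$ implies
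\begin{equation}\label{incl}
\{d_p\le t\}+\partial\chi(p)\subset\{d^\Phi_p\le t+\gamma(p)\},
\end{equation}
so a translate of $\Sigma_j'$ lies in $\Sigma_{p_j}$.

For $t\ge1$ let $f=\omega e^{it\phi}$, extended by zero, and $f_j=\psi_j(\nabla\phi)f$. Let $P_j$ be the Fourier multiplier with symbol $\psi_j(\cdot/t)$. Then $P_jf(y)=\int k_j(z)f(y+z/t)\,dz$, where $\psi_j(p)=\int k_j(z)e^{i\ip zp}dz$. Since $\sum\|P_jf\|_2^2=\sum\|f_j\|_2^2=\|f\|_2^2$,
\begin{align*}
\Big\|f-\sum P_jf_j\Big\|_2^2&\le\sum\|P_jf-f_j\|_2^2=2\re\sum\ip{f_j}{f_j-P_jf}\\
&\le2\sum\int|k_j(z)|\int_{\Sigma'_j}\big|f(y+z/t)-e^{i\ip{z}{\nabla\phi(y)}}f(y)\big|\,dy\,dz .
\end{align*}
To estimate the $j$-th term, put $\Sigma_{p_j}$ in John position. Then $|k_j(z)|\le C(1+|z|)^{-m-2}$. Let $h=z/t$ and $r=2\sqrt t\,|h|$. From each chord of $\Sigma_j'$ parallel to $h$, remove the two end pieces of length $r$. As $0\le d_{p_j}\le1$ on the chord, its slope is at most $2/r$ in absolute value at distance at least $r/2$ from the ends. The slope is monotone, so the integral of $\phi(y+h)-\phi(y)-\ip{h}{\nabla\phi(y)}$ over the remaining part is at most $4|h|^2/r$. By \eqref{amp}, the chord contributes at most $C(r+t|h|^2/r+\eps+b\sqrt{|h|})$. With \eqref{pack} we get
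\[
\Big\|f-\sum P_jf_j\Big\|_2^2\le C(\eps+bt^{-1/2}).
\]
By Plancherel's theorem the left side equals $\|\mathcal I(t)-(t/2\pi)^{m/2}\mathcal J(t)\|_2^2$, where
\[
\mathcal J(t)(p)=\int_D\sum_j\psi_j(p)\psi_j(\nabla\phi(y))\,\omega(y)e^{it(d_p(y)+\gamma_0(p))}dy .
\]
Now \eqref{supp} gives (i). Next, $\|\mathcal J(t)\|_2\le C(1+|t|)^{-m/2}$ for all real $t$. For $|t|\ge1$ this is Plancherel's theorem, and for $|t|\le1$ it follows from \eqref{pack}--\eqref{incl}. By \eqref{supp} the spectrum of $\mathcal J$ in $t$ lies in $[0,1]$. So $\mathcal J'$ is the convolution of $\mathcal J$ with a fixed Schwartz function and satisfies the same bound. This gives (ii).
\end{proof}

\section{Zeros of the Fourier transform}\label{zeros}

\subsection{Factorization}\label{factor}

Let $F=\widehat{1_K}$ and $G=\widehat{1_L}$, so that $F\check F=G\check G$. The positive part of the divisor of $F/G$ is the reflection of its negative part. By (C1) it is the divisor of a function $B$ of order at most $1$, with $B(0)=1$. Then $F\check B/(GB)=e^{l}$ with $l$ linear. Replacing $B$ by $Be^{l/2}$, we get
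\begin{equation}\label{AB}
F=AB,\qquad G=A\check B
\end{equation}
with $A$ entire. By Hadamard's theorem, $B\check B(z\zeta)=\prod(1-z^2/z_j^2)$, where the $z_j$ are the zeros of $z\mapsto B(z\zeta)$. For $|\zeta|=1$, Jensen's formula for $F$ shows that at most $Cr$ of them have $|z_j|\le r$. So $B\check B$ is of exponential type. Since $B^2=B\check B\,F/G$, the same holds for $B$ and $A$. These formulas also show that $|A|$ and $|B|$, like $|F|$ and $|G|$, are invariant under $\zeta\mapsto-\bar\zeta$. Replacing $L$ by $-L$ exchanges the roles of $A$ and $B$.

We use limit sets of plurisubharmonic functions, as in \cite{Si}. A \emph{limit pair} $(\alpha,\beta)$ is an $L^1_{\rm loc}$-limit of
\[
\alpha_k(\zeta)=R_k^{-1}\log|A(R_k\zeta)|,\qquad\beta_k(\zeta)=R_k^{-1}\log|B(R_k\zeta)|,\qquad R_k\to\infty .
\]
By (C2), the limit pairs form a nonempty compact set. It is invariant under the dilations $\beta^t=t^{-1}\beta(t\,\cdot)$. Both functions vanish at $0$ and are at most $C|\zeta|$. Moreover,
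\begin{equation}\label{sum}
\alpha(\zeta)+\beta(\zeta)\le h_K(\im\zeta),\qquad\alpha(\zeta)+\beta(-\zeta)\le h_L(\im\zeta).
\end{equation}
Equality holds on $i\R^n$, because $F(iRu)\ge cR^{-n}e^{Rh_K(u)}$ for bounded real $u$ and $R\ge1$. By the maximum principle it holds on every line $\C u$ with $u$ real. From (C2) and \eqref{sum} we obtain, for $\zeta_k\to\zeta$,
\begin{equation}\label{point}
(\alpha_k+\beta_k)(\zeta_k)\to h_K(\im\zeta)\quad\Longrightarrow\quad\beta_k(\zeta_k)\to\beta(\zeta),
\end{equation}
and the analogous statement for $L$.

Let $\fm_u$ be the Riesz measure of $z\mapsto\beta(zu)$. It is even and bounded by $w_K(u)/2\pi$ times Lebesgue measure on $\R$. On the union of the lines $\C u$, the upper semicontinuous functions $\alpha,\beta$ have a continuous sum. So they are continuous there, and $\fm_u$ depends continuously on $u$. Thus
\[
\theta_\delta(s,u)=\delta^{-1}\fm_u\big([s-\delta/2,s+\delta/2]\big)\le w_K(u)/2\pi
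\]
is a continuous function.

The real vectors $u$ with $\partial_u\bar\partial_u\beta=0$ form a subspace $E(\beta)$, since the complex Hessian is nonnegative. \emph{We fix a limit pair for which $\dim E(\alpha)+\dim E(\beta)$ is maximal, together with its sequence $R_k$.}

\begin{lemma}\label{summands}
There are compact convex sets $X,Y$ satisfying \eqref{XY} such that, for $u\in\R^n$, the conditions $u\in E(\beta)$, $\fm_u=0$ and $w_Y(u)=0$ are equivalent. They imply $\beta(\zeta+zu)=\beta(\zeta)+h_Y(u)\im z$. The same holds for $\alpha$ and $X$.
\end{lemma}

\begin{proof}
Let $(\bar\alpha,\bar\beta)$ be a limit of $\frac1{\log T}\int_1^T(\alpha^t,\beta^t)\frac{dt}t$ along a sequence $T\to\infty$. This pair is positively homogeneous and satisfies \eqref{sum}, again with equality on the lines $\C u$. As in \eqref{point}, the convergence is pointwise on these lines. In each half-plane $\pm\im z>0$, the function $\bar\beta(zu)$ is harmonic, homogeneous and invariant under $z\mapsto-\bar z$. So it is a multiple of $\im z$ there, and $\bar\beta=0$ on $\R^n$.

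For real $\xi,u$, semicontinuity gives $\limsup_{s\to\infty}\bar\beta(\xi+isu)/s\le\bar\beta(iu)$. The Phragm\'en--Lindel\"of theorem yields $\bar\beta(\xi+iu)\le\bar\beta(iu)$. Hence $\bar\beta(iu)=\sup_\xi\bar\beta(\xi+iu)$, which is convex in $u$ by the three lines theorem. It is therefore a support function $h_Y(u)$. Define $X$ in the same way from $\bar\alpha$. Equality in \eqref{sum} gives \eqref{XY}.

If $u\in E(\beta)$, positivity of the complex Hessian shows that $\partial_u\beta$ is holomorphic. It is constant by the growth of $\beta$. With the symmetry of $\beta$ this gives the stated formula, and $\fm_u=0$. If $\fm_u=0$, then $\beta(zu)$ is real linear in $z$, so $w_Y(u)=0$. Finally let $w_Y(u)=0$. By Liouville's theorem, $\bar\beta\le h_Y(\im\cdot)$ implies $\partial_u\bar\partial_u\bar\beta=0$. So the nonnegative measures $\partial_u\bar\partial_u\beta^t$ tend to $0$ along some sequence of values of $t$. A subsequence produces a limit pair $(\alpha',\beta')$ with $E(\alpha')\supset E(\alpha)$ and $E(\beta')\supset E(\beta)+\R u$. By maximality, $u\in E(\beta)$.
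\end{proof}

With the normalization of Section \ref{structure}, $\beta$ is invariant under translations by $E+iE$.

\subsection{Zeros on lines}

Write $R=R_k$. We call $F$ \emph{large} at $\zeta$ if $|F(\zeta)|\ge R^{-4n}e^{h_K(\im\zeta)}$, and similarly for $G$. Consider lines $\zeta_k+zu_k$, where $\zeta_k/R\to\zeta$ and $u_k\to u$ in $\R^n$. A function is \emph{large above} if it is large at a point with $z=O(R)$ and $\im z\ge R^{1/3}$. \emph{Large below} means the same with $\im z\le-R^{1/3}$. The \emph{zero measure} of a function is $R^{-1}\sum\delta_{z_j/R}$, summed over its zeros on the line.

\begin{lemma}\label{lines}
\emph{(i)} Suppose that $\im\zeta_k$ is bounded and $F$ is large above and below, or that $\zeta_k$ is real and $F,G$ are large on the same side. Then the zero measure of $B$ tends to the Riesz measure of $\beta(\zeta+zu)$.

\emph{(ii)} If $u\in E$ and $F$ is large at a point with $z=O(R)$, the zero measure of $B$ tends to $0$.

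\emph{(iii)} If $u\in E$, $\zeta_k$ is real, and $F,G$ are large on opposite sides, the zero measure of $A$ tends to $w_K(u)/2\pi$ times Lebesgue measure on $\R$.
\end{lemma}

\begin{proof}
Let $F$ be large above, with $\im\zeta_k$ bounded. On the upper half of the line, $\log|F|-h_K(u_k)\im z\le C$. After rescaling by $R$, this function tends to $0$ in $L^1_{\rm loc}$. Otherwise (C2) and the maximum principle would make it at most $-cR$ on $R$ times a fixed disc, along a subsequence. By harmonic measure it would then be at most $C-c\im z$ for $z=O(R)$, contrary to largeness. So \eqref{point} identifies the limit of $\beta_k$ on the upper half of the line. The same works below. On a real line, $|\check B|$ at $z$ equals $|B|$ at $\bar z$, so largeness of $G$ identifies the limit on the opposite half. This proves (i).

In (ii), $\beta$ is constant on the limit line. By (C2) and \eqref{point}, every limit of the restrictions of $\beta_k$ is at most this constant and attains it. So it is constant. In (iii) it follows that the restrictions of $\alpha_k$ tend to $h_K(u\im z)$ plus a constant, since $h_K=h_L$ on $E$.
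\end{proof}

\begin{lemma}\label{rouche}
Consider a sequence $T\to\infty$, numbers $w$ tending to a positive limit, and entire functions with $|f(z)|\le T^Ce^{w(\im z)_-}$. Let $\sM(z)=a+be^{iwz}$ with fixed $a\neq0$ and $b$, and assume $\int_{-2T}^{2T}|f-\sM|=o(T)$. Then $|f(x+i\sqrt T)|\ge|a|/2$ for some $x\in[-T,T]$. Moreover, for fixed $y_0$, all but $o(T)$ zeros of $f$ in $\{|z|\le T,\ \im z\ge-y_0\}$ lie within $o(1)$ of distinct zeros of $\sM$.
\end{lemma}

If $b\ne0$, the corresponding statement holds in the lower half-plane.

\begin{proof}
The function $\rho=f-\sM$ has spectrum in $[0,w]$. Hence $\rho(\cdot+iy)=\rho*k_y$ with kernels that satisfy $|k_y(x)|\le C_Ne^{wy_-}r^{-1}(1+|x|/r)^{-N}$ for all $N$, where $r=1+|y|$. Let $\mathcal G\subset[-T,T]$ be the set where the maximal function of $\rho1_{[-2T,2T]}$ is at most $\eps$. If $\eps\to0$ slowly, its complement in $[-T,T]$ has measure $o(T)$, and
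\[
|\rho(z)|\le C\eps\Big(1+\frac{|\re z-x|}{1+|\im z|}\Big)e^{w(\im z)_-}\qquad(x\in\mathcal G,\ |z-x|\le4\sqrt T).
\]
This gives the first claim. Apply Jensen's formula at $x+iy_1$, with $y_1$ a large constant, and use the global bound for radii above $\sqrt T$. We find that $f$ has at most $Cr$ zeros within distance $r\ge1$ of any $x\in\mathcal G$. Using the endpoints of the intervals complementary to $\mathcal G$, we see that only $o(T)$ zeros satisfy $\operatorname{dist}(\re z,\mathcal G)>1+|\im z|$.

Rouch\'e's theorem applies to the remaining zeros with $\im z\le\sqrt T$. For $y\ge\sqrt T$, Jensen's inequality in the upper half-plane at $x+i\sqrt T$ shows that at most $Cy\log T/\sqrt T$ zeros have $y\le\im z\le2y$ and $|\re z-x|\le4y$. Summing over $O(T/y)$ points $x\in\mathcal G$ and over dyadic $y$ gives $O(\sqrt T\log^2T)$ zeros.
\end{proof}

\subsection{Short windows}

Lemma \ref{lines} holds for all convergent sequences of lines, hence uniformly on bounded families. Let $\delta_j\to0$ and $\Lambda_j\ge1$ be given. If $k=k_j$ grows fast enough, the lemma therefore counts the zeros in discs of radius $T=\delta_jR$ with error $o(T)$, even when $O(R)$ is replaced by $O(\Lambda_jR)$. We assume this, as well as $\Lambda_j\le R$ and $\sqrt T\ge R^{1/3}$, and we drop the index $j$.

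Let $u\in\R^n$ and $v\in E$ tend to nonzero limits, let $s$ be bounded, and let $\zeta\in sRu+E$ with $\zeta=O(\Lambda R)$. For scalars with $|\lambda|=|\lambda'|\le R^{3n}$ put
\[
f(\tau,z)=\lambda e^{i\tau h_K(v)+izh_K(u)}F(\zeta+\tau v+zu).
\]
Define $g$ in the same way from $\lambda'$, $L$ and $G$. Write $t_1=e^{i\tau w_K(v)}$ and $t_2=e^{izw_K(u)}$. A fixed polynomial in $t_1,t_2$ is a \emph{model} of a function on a set if the mean of the absolute value of their difference over this set tends to $0$. Part (i) below does not involve $v$.

\begin{lemma}\label{models}
Assume $\theta_\delta(s,u)\ge c>0$.

\emph{(i)} Let $f(0,\cdot)$ and $g(0,\cdot)$ have the nonzero models $a+bt_2$ and $a'+b't_2$ on $[-2T,2T]$. Then $(a',b')$ is a unimodular multiple of $(\bar b,\bar a)$. If $ab\ne0$, at least $cT/2$ zeros of the first model in $|z|\le T$ are within $o(1)$ of a zero of $B$.

\emph{(ii)} Let $f$ and $g$ have the nonzero models $\sM=\sum_{i,j=0}^1c_{ij}t_1^it_2^j$ and $\sM'=\sum_{i,j=0}^1 c'_{ij}t_1^it_2^j$ on $[-3T,3T]^2$. Then
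\begin{equation}\label{Q}
\mathcal Q:=|c_{00}|^2-|c_{01}|^2+|c'_{00}|^2-|c'_{01}|^2=0 .
\end{equation}
\end{lemma}

\begin{proof}
Since $|f|=|g|$ at real points, the two models have the same modulus for $|t_1|=|t_2|=1$.

(i) We have $\{|a|,|b|\}=\{|a'|,|b'|\}$. If $b=a'=0$ or $a=b'=0$, there is nothing to prove. In all other cases, Lemmas \ref{rouche} and \ref{lines}(i) and the invariance of $\beta$ show that $B$ has at least $(c-o(1))T$ zeros in $|z|\le T$. They are zeros of $f$, and their conjugates are zeros of $g$. By Lemma \ref{rouche} this excludes $b=b'=0$ and $a=a'=0$. If $ab\ne0$, the same lemma gives the last claim and shows that $-a'/b'=-\bar b/\bar a$.

(ii) By the kernel estimate in the proof of Lemma \ref{rouche}, the supremum of $|f-\sM|+|g-\sM'|$ over a complex bidisc of any fixed radius tends to $0$ in mean over the centers in $[-2T,2T]^2$. So for each fixed unimodular value of $t_1$ with $\sM(t_1,\cdot)\neq0$, part (i) applies on all but $o(T)$ of the corresponding lines $\tau=\mathrm{const}$.

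Suppose that the matrix $(c_{ij})$ has rank two. Choose $t_1^0$ with $|t_1^0|=1$ such that $\sM(t_1^0,\cdot)$ has a root $t_2^0\ne0,\infty$. Both partial derivatives of $\sM$ are nonzero there. The points $(\tau,z)$ with $(t_1,t_2)=(t_1^0,t_2^0)$ form a grid. By (i), there are $c'T^2$ grid points near which $B$ has a zero and $f$ is uniformly close to $\sM$. In a small fixed neighborhood of such a point, the zero set of $f$ is a connected smooth curve. So $B$ vanishes on it, and it meets the line $z=\mathrm{const}$ through the grid point. One of these lines therefore carries $c''T$ zeros of $B$, and $F$ is large somewhere on it. This contradicts Lemma \ref{lines}(ii).

Hence $\sM=m(t_1)(a+bt_2)$ with $m$ of degree at most one. By (i), $\sM'=m'(t_1)(\bar b+\bar at_2)$, where $|m|=|m'|$ on the unit circle. Thus $\mathcal Q=(|m(0)|^2-|m'(0)|^2)(|a|^2-|b|^2)$. Suppose that $|m(0)|\ne|m'(0)|$. Then the constant term dominates in one of $m,m'$, and the linear term in the other. Apply Lemma \ref{rouche} on a real line $z=\mathrm{const}$ on which the models are valid and nonzero. One of $F,G$ is large above and has $o(T)$ zeros in the closed upper half of the disc $|\tau|\le T$. The other has the same properties below. So $A$ has $o(T)$ zeros in the disc, contrary to Lemma \ref{lines}(iii).
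\end{proof}

\section{Proofs}\label{proofs}

We first derive the corollaries from Theorem A, and Theorem A from Theorems \ref{T1}--\ref{T3}.

\subsection{Proof of Corollaries \ref{C1} and \ref{C2}}

The directly indecomposable summands of a convex body are unique up to order and translations \cite[Section 3.2]{S}. So every direct decomposition of $K$ is obtained by grouping them, and Corollary \ref{C1} follows.

In a direct sum of two sets of positive dimension, every extreme point has two independent outer normals. Hence the bodies in Corollary \ref{C2} are directly indecomposable. A point with positive generalized Gauss curvature is extreme and has a unique normal, and so does every extreme point of $K+tB_2^n$. \qed

\subsection{Proof of Theorem A}

Sufficiency is \eqref{example}. We prove necessity by induction on $n$, the case $n=1$ being trivial. If $\dim Y\le1$, then $L$ is a translate of $K$. If $\dim E\le1$, then by Theorem \ref{T1} the measure $S_K-S_{-L}$ is carried by at most two opposite points. Its mass and its centroid vanish, so $L$ is a translate of $-K$. We may thus assume $2\le\dim E\le n-2$.

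Let $\cV_K(x)=|K(x)|$. This function is positive, Lipschitz and log-concave on $Z$. We show that it is constant. Fix a unit vector $e\in E$. Outside $E$, the measure $\sigma_K$ is carried by $E'\perp e$. Hence
\begin{equation}\label{first}
\int_Z\partial_e\cV_K=\int_{u\in E}\ip ue\,dS_K=-\frac12\int_{u\notin E}\ip ue\,d\sigma_K=0 .
\end{equation}
We claim that the finite signed measure $\partial_e^2\cV_K$ satisfies
\begin{equation}\label{BL}
\partial_e^2\cV_K(\operatorname{int}Z)\le-c\int_Z(\partial_e\cV_K)^2 .
\end{equation}
This is a strict form of the inequality of Brascamp and Lieb \cite{BL}, and we use Reilly's formula as in \cite{KM}. First let $Z$ and $\cV=e^{-U}$ be smooth, with $U$ convex, and integrate with respect to $\cV\,dx$. Let $a$ be the mean of $\partial_eU$, and let $\varphi$ solve the Neumann problem $\Delta\varphi-\ip{\nabla U}{\nabla\varphi}=a-\partial_eU$. Put $s=\int(\partial_eU-a)^2$. Integration by parts and Reilly's formula on the convex domain $Z$ give
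\[
s=\int D^2U(e,\nabla\varphi),\qquad s\ge\int|D^2\varphi|^2+\int D^2U(\nabla\varphi,\nabla\varphi).
\]
Since $D^2U(e-\nabla\varphi,e-\nabla\varphi)\ge0$, we get $\int\partial_e^2U\ge s+\int|D^2\varphi|^2$. Poincar\'e's inequality gives $\|\nabla\varphi\|_2\le C\|\Delta\varphi\|_2$, so $s\le C\int|D^2\varphi|^2$. Here $C$ depends only on the dimension, the diameter of $Z$ and the Lipschitz constant of $U$. Therefore $\int_Z\partial_e^2\cV\,dx\le a^2\int_Z\cV\,dx-cs$. Mollifying $U$, exhausting $Z$ by smooth convex domains and using \eqref{first}, we obtain \eqref{BL}. The same holds for $L$.

Put $\xi_K(x)=-\int\ell\,dS_{K(x)}$. By \eqref{gamma} we have $h_{K(\tilde x)}\le h_{K(x)}-\ip{\tilde x-x}{\ell}$ on the support of $S_{K(x)}$. With $N=\dim V$, Minkowski's inequality gives, for all $x,\tilde x\in Z$,
\[
N\,\cV_K(x)^{1-1/N}\cV_K(\tilde x)^{1/N}\le N\,\cV_K(x)+\ip{\xi_K(x)}{\tilde x-x}.
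\]
So on a chord of $Z$ with direction $e$, the one-sided derivative of $\cV_K$ is at least $\ip{\xi_K}e$ at the final point and at most $\ip{\xi_K}e$ at the initial point. As $\ell$ is odd, Theorem \ref{T3} and \eqref{BL} yield
\[
0=\int_{\partial Z}\ip\nu e\ip{\xi_K+\xi_L}e\,dx\le\partial_e^2(\cV_K+\cV_L)(\operatorname{int}Z)\le-c\int_Z(\partial_e\cV_K)^2 .
\]
Thus $\cV_K$ is constant. By the equality case of the Brunn--Minkowski inequality, the sections $K(x)$ are translates of each other, and so are the sets $X(x)$. By convexity the translation vector is an affine function of $x$. Let $Z'$ be its graph over $Z$. Up to translations, $K=Z'\oplus K'$ and $L=Z'\oplus L'$ with convex bodies $K',L'$ in $V$. The Fourier transforms factor, so $g_{K'}=g_{L'}$. The induction hypothesis finishes the proof. \qed

\subsection{Proof of Theorem \ref{T1}}\label{proofT1}

Fix a ball $N\subset\R^{m}$, where $m=n-1$, and a compact interval $J\subset(0,\infty)$. We claim that
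\begin{equation}\label{key}
\lim_{\delta\to0}\limsup_{k\to\infty}\int_J\int_N\theta_\delta(s,v(p))\,\Big||I_K|^2-|I_{-L}|^2\Big|(sR_k,p)\,dp\,ds=0 .
\end{equation}
Let $\mathcal Q=|I_K|^2-|I_{-L}|^2$, and let $\Sigma^2$ be the sum of the four numbers $|I_{\pm K}|^2$, $|I_{\pm L}|^2$. In \eqref{ends} for $K$ and $L$, freeze the coefficients and the powers of $\tau$ at $\tau=sR_k$. Let $\mathcal E(s,p)$ be the mean square of the resulting errors over $|\tau-sR_k|\le3\delta R_k$. By Lemma \ref{basic} and \eqref{slow}, we have $\iint\Sigma^2\le C$ and $\iint\mathcal E\le\eps$, where $\eps=C\delta^{2/5}$.

If \eqref{key} fails, then for a sequence $\delta\to0$ and arbitrarily large $k$ there are points $(s,p)$ at which
\[
\theta_\delta\,|\mathcal Q|\ge c\,(1+\Sigma^2+\mathcal E/\eps).
\]
Since $|\mathcal Q|\le\Sigma^2$ and $\theta_\delta\le C$, this implies
\[
\theta_\delta\ge c,\qquad\Sigma\ge c,\qquad|\mathcal Q|\ge c\,\Sigma^2,\qquad\mathcal E=o(\Sigma^2).
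\]
Dividing by $\Sigma$ and passing to a subsequence, we get models with $|a|\ne|b'|$. This contradicts Lemma \ref{models}(i), and \eqref{key} follows.

By \eqref{key} and Lemma \ref{basic}(i), the measure $\fm_{v(p)}(J)\,d(\mu_K-\mu_{-L})(p)$ vanishes in the interior of $N$. Now $N$, $J$ and the coordinates are arbitrary, and $\fm_u\ne0$ for $u\notin E$. So $S_K=S_{-L}$ outside $E$. Exchanging $A$ and $B$ gives the second statement. \qed

\subsection{Proof of Theorem \ref{T2}}

If $u\in E'$, then $\pi K^{\pm u}=Z$. Outside $E\cup E'$ the measure $S_K$ is even. For the first claim it is therefore enough to fix $e\in E$ and to show that $h_{K^u}(e)\le h_{K^{-u}}(e)$ almost everywhere outside $E\cup E'$. Put
\[
r_\pm(p)=h_{K^{\pm v(p)}}(e),\qquad l(p)=h_{K^{v(p)}}(-e).
\]
These functions are upper semicontinuous. They are the same for $L$, since $Y\subset E^\perp$.

\medskip\noindent\textbf{Step 1. An inequality between Blaschke sums.}
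Let $\cL_K(\eta)=\int_Ke^{\ip x\eta}dx$ and $P(\eta)=B(i\eta)B(-i\eta)$. The function $P$ is even and divides $\cL_K\cL_L$. For real $\eta,u$ put
\[
\Gamma_f(\eta,u)=\sum_{f(\eta+su)=0,\ \re s>0}\log\Big|\frac{s+1}{s-1}\Big| .
\]
Then $\Gamma_P\le\Gamma_{\cL_K}+\Gamma_{\cL_L}$, and Jensen's inequality in the half-plane gives
\begin{equation}\label{jensen}
\Gamma_{\cL_K}(\eta,u)\le h_K(u)+\log\cL_K(\eta)-\log\cL_K(\eta+u).
\end{equation}
By Hadamard's theorem there is a constant $c_0$ such that, for $r>0$,
\[
\log\Big|\frac{P(\eta+ru)}{P(\eta-ru)}\Big|=c_0r+\Gamma_P(\eta,-ru)-\Gamma_P(\eta,ru).
\]
For $r=R_k$, the sums are $o(r)$ by \eqref{jensen}, and the left side is $o(r)$ by \eqref{point}. So $c_0=0$. For $r=1$ the left side is symmetric in $\eta$ and $u$, as $P$ is even. Hence, for $\rho,R>0$ and real $v$,
\begin{equation}\label{three}
\Gamma_P(\rho e,-Rv)\le\Gamma_P(\rho e,Rv)+\Gamma_P(Rv,-\rho e).
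\end{equation}

\noindent\textbf{Step 2. Good directions.}
Suppose that the claim fails. In suitable coordinates there are $\kappa>0$, an interval $J$ and an open ball $N_0$ with the following properties. For $p\in N_0$, both $\fm_{v(p)}(J)$ and its analogue for $\alpha$ are at least $c_1>0$. In particular, $\mu_{\pm K}$ and $\mu_{\pm L}$ equal one measure $\mu$ on $N_0$. Moreover, $r_+-r_-\ge\kappa\,w_K(v(p))$ on a subset of $N_0$ of positive measure.

Fix $\eps>0$. Below, $c_1$ and $C_1$ do not depend on $\eps$. The constants $c$ and $C$ may depend on $\eps$, but not on $\rho$ or $k$. Choose a compact part $U$ of the above subset, with $\mu(U)>0$, on which $p$, $r_\pm$ and $l$ vary by less than $\eps$. Fix $p_0\in U$ and let $r_\pm^0$, $l^0$ be the values at $p_0$. By compactness there is $t>0$ such that, on the closure of every small neighborhood $N$ of $U$ and with $v=v(p)$,
\begin{equation}\label{usc}
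|p-p_0|\le\eps,\qquad r_\pm\le r^0_\pm+\eps,\qquad h_K(v-te)-h_K(v)\le t(l^0+\eps).
\end{equation}
The last difference is the same for $L$.

Let $R=R_k$ and $W(p)=\min\{W_K(R,p),W_L(R,p)\}$. The version of \eqref{key} for $A$ compares $|I_K|$ with $|I_L|$. With Lemma \ref{basic}(i), it gives $\liminf_k\int_J\int_N\min\{|I_K|,|I_L|\}^2\ge c_1\mu(U)$. Lemma \ref{local}(i), with $H$ large, then gives
\begin{equation}\label{mass}
\liminf_{k\to\infty}\int_NW^2dp\ge c,
\end{equation}
where $c$ does not depend on $N$.

Call $y\in D$ \emph{good} if $\nabla\phi(y)\in U$ and if the corresponding face $\mathcal F$ and the point $x=(y,\phi(y))$ satisfy $x+\lambda(x-\mathcal F)\subset\mathcal F$. By (L), the measure of the good set tends to $\mu(U)$ as $\lambda\to0$. For $p\in N$, the centroid $y(p)$ of Lemma \ref{basic}(ii), with $\tau=R$, lies in $\{y:\min_{q\in\bar N}d_q(y)\le m/R\}$. This set contains the good set, and its measure tends to $\mu(\bar N)$. Call $p\in N$ good if its centroids for $K$ and for $L$ are both good. By Lemma \ref{basic}(ii), we can fix $N$ and $\lambda$ so that \eqref{mass} remains true, with a smaller $c$, for the integral over the good $p$.

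Let $p$ be good. The depth $h_K(v)-\ip\cdot v$ is affine and nonnegative on $K$, and it is at most $m/R$ at the boundary point over $y(p)$. So it is at most $C/R$ on the whole face $\mathcal F$ of that point. Choose $x^*\in\mathcal F$ extreme in the direction $\pm e$, and integrate over $x^*+\rho^{-1}(K-x^*)$. For $\rho\ge1$ this gives
\begin{equation}\label{lower}
\frac{\cL_K(Rv+\rho e)}{\cL_K(Rv)}\ge c\rho^{-n}e^{\rho(r_+^0-\eps)},\qquad
\frac{\cL_K(Rv-\rho e)}{\cL_K(Rv)}\ge c\rho^{-n}e^{\rho(l^0-\eps)} .
\end{equation}
Integration over an inner layer of thickness $c/R$ along the part $\{d_p\le1/R\}$ of the boundary gives
\begin{equation}\label{lower2}
\cL_K(Rv)\ge c\,e^{Rh_K(v)}R^{-(n+1)/2}W(p).
\end{equation}
The same bounds hold for $L$.

\medskip\noindent\textbf{Step 3. The three terms of \eqref{three}.}
We fix $\rho$ large in terms of $\eps$ and then let $k\to\infty$. Put $\varphi_K(s)=e^{-sh_K(v)}\cL_K(\rho e+sv)$. For $s=-\kappa\rho+i\tau$, integrate in the last variable as in \eqref{ends}. This produces a factor of modulus at most $1/|\tau|$, and two boundary integrals with the amplitude
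\[
\exp\big(\rho\ip xe+\kappa\rho(h_K(v)-\ip xv)\big).
\]
Expanding in powers of $p-p_0$, we may freeze $v=v(p_0)$ in the amplitude, at the cost of a factor $e^{C_1\eps\rho}$ in the $L^2$-bounds. By \eqref{usc} and the choice of $\kappa$, the frozen amplitude is at most $e^{\rho(r^0_++C_1\eps)}$ on the faces with normals $\pm v(q)$, $q\in\bar N$. So by Lemma \ref{basic}(i), the quantity $|\tau|^{n+1}\int_N|\varphi_K(-\kappa\rho+i\tau)|^2dp$ is bounded in $\tau$, and its upper limit at infinity is at most $Ce^{2\rho(r_+^0+C_1\eps)}$.

Let $\varpi$ be the harmonic measure of the half-plane $\re s>-\kappa\rho$ at the point $R$. By \eqref{mass}, for large $k$ there is a good $p$ with
\[
\int|\tau|^{n+1}\big(|\varphi_K|^2+|\varphi_L|^2\big)\,d\varpi\le C\,W(p)^2e^{2\rho(r_+^0+C_1\eps)} .
\]
We fix this $p$. Concavity of the logarithm, \eqref{lower} and \eqref{lower2} give
\[
\int\log|\varphi_K|\,d\varpi-\log\varphi_K(R)\le C_1\eps\rho+n\log\rho+C,
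\]
and the same for $L$. By Jensen's inequality, the Green function of this half-plane with pole $R$, summed over the zeros of $s\mapsto P(\rho e+sv)$, is therefore at most $C_1\eps\rho$.

This has two consequences. First, Green functions increase with the domain, so
\begin{equation}\label{G1}
\Gamma_P(\rho e,Rv)\le C_1\eps\rho .
\end{equation}
Second, at most $C_1\eps R$ of these zeros have $|s|\le2R\max J$ and $\re s\ge-\kappa\rho/2$. By Lemma \ref{lines}(i), this disc contains at least $c_1R$ zeros. If $\eps$ is small, half of them have $\re s<-\kappa\rho/2$, and so
\begin{equation}\label{G2}
\Gamma_P(\rho e,-Rv)\ge c_1\rho .
\end{equation}

It remains to estimate $\Gamma_P(Rv,-\rho e)$, the sum of $\log|\frac{s+\rho}{s-\rho}|$ over the zeros of $P(Rv-se)$ with $\re s>0$. By \eqref{usc} and the convexity of $\log\cL_K$, the function
\[
e^{-(l^0+2\eps)s}\,\cL_K(Rv-se)/\cL_K(Rv)
\]
has modulus at most $1$ for $0\le\re s\le tR$. By \eqref{lower}, it is at least $c\rho^{-n}e^{-3\eps\rho}$ at $s=\rho$. Apply Jensen's inequality in the half-disc of radius $tR$, for $K$ and for $L$. For $|s|\le tR/2$, the Green function of the half-disc with pole $\rho$ is at least $\frac12\log|\frac{s+\rho}{s-\rho}|$. So the zeros with $|s|\le tR/2$ contribute at most $C_1\eps\rho$.

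Each of the other zeros contributes at most $C\rho\re(1/s)$. For fixed $\Lambda\ge1$, only $o(R)$ zeros have $|s|\le\Lambda R$, by Lemma \ref{lines}(ii) at the points $\pm iRv$. By \eqref{jensen} we have $\Gamma_P(Rv,-\Lambda Re)\le CR$, so the sum of $\re(1/s)$ over $|s|>\Lambda R$ is at most $C/\Lambda$. Taking $\Lambda$ large, we get $\Gamma_P(Rv,-\rho e)\le C_1\eps\rho$. Together with \eqref{G1} and \eqref{G2}, this contradicts \eqref{three} for small $\eps$. The first claim is proved.

\medskip\noindent\textbf{Step 4. The sections.}
Let $\mathcal N$ be the set of unit vectors $u\notin E$ with $\pi K^u=\pi K^{-u}$, and let $u'=u-\pi u$. For $u\in\mathcal N$ and $x\in\pi K^u$,
\[
w_{K(x)}(u')=w_K(u)\ge h_M(u')\ge w_{K(x)}(u').
\]
In particular $|u|\le C|u'|$. Almost every boundary point of $K$ over $\operatorname{int}Z$ has its normal in $\mathcal N$. Hence
\begin{equation}\label{slabs}
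K=\mathcal C\cap(Z+V),\qquad\mathcal C=\bigcap_{u\in\mathcal N}\{\ip\cdot u\le h_K(u)\}.
\end{equation}
The sections over $Z$ contain balls of a fixed radius, and their defining half-spaces move with bounded speed. So the sections of $\mathcal C$ are Lipschitz in a neighborhood of $Z$. By the coarea formula, $\int(h_M-w_{K(x)})\,dS_{K(x)}=0$ for almost all $x$. By continuity this holds for all $x\in Z$, which is \eqref{width}. The roles of $K$ and $L$ are symmetric. \qed

\subsection{Proof of Theorem \ref{T3}}

Write $E=\R^{d-1}\times\R$ and $V=\R^m\times\R$. Let $v=(p,-1)\in E$, $u'=(q,-1)\in V$ and $u=u'+\ell(u')$, where $p$ and $q$ range over fixed balls $N$ and $Q$.

\medskip\noindent\textbf{Step 1. The coefficients of the sections.}
For $x\in Z$ and $z\ge1$, define elements of $L^2(Q)$ by
\[
\omega_\pm(x,z)=e^{iz\gamma_\pm(x,u')}I_{\pm K(x)}(z,q).
\]
Their norms are bounded. By \eqref{ends} and \eqref{gamma},
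\begin{equation}\label{fibre}
-iz\Big(\frac z{2\pi}\Big)^{m/2}e^{iz(h_K(u)-\ip x{\ell(u')})}\,\widehat{1_{K(x)}}(zu')=\omega_+-e^{izw_K(u)}\overline{\omega_-}.
\end{equation}
By \eqref{width}, Lemma \ref{local} applies to $\pm K(x)$, with $\Phi$ the lower function of $M$ and $\gamma=\gamma_++\gamma_-$. So \eqref{slow} holds for $\omega_\pm(x,\cdot)$, uniformly in $x$. We need two more properties. The first is
\begin{equation}\label{holder}
\|\omega_\pm(x,z)-\omega_\pm(\tilde x,z)\|^2\le Cz|x-\tilde x| .
\end{equation}
Indeed, up to a phase that changes by $O(z|x-\tilde x|)$, $\omega_\pm$ is the unitary Fourier transform of $1_{D_x}e^{iz\phi_x}$, where $\phi_x$ is the lower function of $\pm K(x)$. Each section lies in the parallel body of the other at distance $C|x-\tilde x|$. So Steiner's formula bounds $|D_x\triangle D_{\tilde x}|$ and $\int_{D_x\cap D_{\tilde x}}|\phi_x-\phi_{\tilde x}|$ by $C|x-\tilde x|$, and \eqref{holder} follows.

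The second property is that for every $\eps>0$ there is $b$, independent of $z$, such that
\begin{equation}\label{bv}
x\mapsto\omega_\pm(x,z)\text{ satisfies \eqref{amp} on every segment }J\subset Z .
\end{equation}
The function $\omega_\pm(x,\cdot)$ extends holomorphically to the upper half-plane, with polynomial growth, and it is bounded on $\R$. So it is the Poisson integral of its boundary values. By \eqref{slow} and Lemma \ref{local}(i), for small $\delta$ and large $H$ it is within $\eps/2$ of
\[
\omega^\circ(x)=1_{\{\gamma(x,u')\le H/z\}}\,\omega_\pm(x,z+i\delta z)=c_\delta\,z^{m/2}\int_0^\infty e^{(i-\delta)t}\,a_t(x,q)\,dt ,
\]
where $c_\delta$ is a complex constant and
\[
a_t(x,q)=1_{\{\gamma(x,u')\le H/z\}}\,\big|\{y\in D_x:d_q(y)+\gamma_\pm(x,u')\le t/z\}\big| .
\]
The function $d_q(y)+\gamma_\pm(x,u')$ differs from $\phi_x(y)$ by an affine function of $(x,y)$, so it is jointly convex. By Brunn's theorem, $a_t$ is unimodal along segments in $Z$. By \eqref{incl}, $z^{m/2}a_t\le(t+H)^mW_M(z,q)$. Thus, for fixed $q$, the supremum of $\omega^\circ$ and its variation along a segment are at most $CW_M(z,q)$. Since $\int W_M^2\,dq\le C$, we get $\int_{J\cap(J-h)}\|\omega^\circ(x+h)-\omega^\circ(x)\|^2dx\le C|h|$. This proves \eqref{bv}.

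\medskip\noindent\textbf{Step 2. The expansion at the ridge.}
Fix a compact interval $J\subset(0,\infty)$ and a large $\Lambda$. Let $R=R_k$, $z=sR$ with $s$ near $J$, and $\tau\in[\Lambda R/2,3\Lambda R]$. Write $F(\tau v+zu)$ as an integral over $Z$ and integrate by parts in $x_d$. By \eqref{fibre},
\begin{align}\label{four}
-(\tau-z\ell_d)\,z\Big(\frac\tau{2\pi}\Big)^{\frac{d-1}2}\Big(\frac z{2\pi}\Big)^{\frac m2}&e^{i\tau h_K(v)+izh_K(u)}F(\tau v+zu)\nonumber\\
&=\sum_{i,j=0}^1c_{ij}\,t_1^it_2^j+O\big(\tau^{\frac{d-1}2}z^{1+\frac m2}|\widehat\lambda(\tau v+zu)|\big).
\end{align}
Here $\ell_d$ is the last coordinate of $\ell(u')$, and $\lambda$ is the measure $1_{Z+V}\,\partial_{x_d}1_{\mathcal C}$, with $\mathcal C$ as in \eqref{slabs}. The coefficients are
\[
c_{00}=I_Z[\omega_+](\tau,p),\qquad c_{01}=-I_Z[\overline{\omega_-}](\tau,p),
\]
with the amplitudes restricted to the lower boundary of $Z$, and the analogous integrals $c_{10},c_{11}$ over the upper boundary.

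We show that the remainder is small. By a partition of unity, $\lambda$ is a finite sum of measures $a(y)\,dy$ carried by graphs of Lipschitz convex functions $\psi(y)$. The vertical directions of these graphs lie in $V$, and $a$ is bounded, compactly supported and of bounded variation. Fix a vertical frequency $|\eta|\le CR$ and put $f=ae^{-i\eta\psi}$. Then
\[
\int\big|f(y+h)-e^{-i\eta\ip h{\nabla\psi(y)}}f(y)\big|\,dy\le C(|h|+R|h|^2).
\]
Let $k$ be a Schwartz kernel at scale $1/(\Lambda R)$ whose Fourier transform is $1$ for $|\xi|\le\Lambda R/8$ and $0$ for $|\xi|\ge\Lambda R/4$. For large $\Lambda$ it reproduces the plane waves in this estimate. So $\|f-k*f\|_1\le C/(\Lambda R)$. As $f$ is bounded, $\|f-k*f\|_2^2$ obeys the same bound. Integration in $\eta$ gives
\[
\int_{|\pi\xi|\ge\Lambda R/4,\ |\xi-\pi\xi|\le CR}|\widehat\lambda(\xi)|^2d\xi\le C/\Lambda .
\]
Hence the squared $L^2(N\times Q)$-norm of the remainder in \eqref{four} has mean at most $C/\Lambda^2$ over our range of $\tau$ and $z$.

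Next, the $c_{ij}$ are bounded in $L^2(N\times Q)$ and vary slowly. In the variable $z$ this follows from \eqref{slow} and Lemma \ref{basic}(i). In the variable $\tau$ we apply Lemma \ref{local}(ii) to $\pm Z$, with $\Phi=\phi$ and $\chi=0$. Given $\eps$, take $b$ from \eqref{bv}, and then $H$ with $bH^{-1/2}\le\eps$. Over a segment in $\{d_p\le H/\tau\}$, the boundary of $Z$ stays within $H/\tau$ of a segment in $Z$. By \eqref{holder} and \eqref{bv}, condition \eqref{amp} holds with $\eps+C(H/\Lambda)^{1/2}$ in place of $\eps$.

Now freeze the coefficients and the algebraic factors of \eqref{four} on a square of side $6\delta R$, replacing $\tau-z\ell_d$ by $\tau$. We have shown that the mean square error, integrated over $N\times Q$ and averaged over the centers $(\tau,z)\in[\Lambda R,2\Lambda R]\times RJ$, tends to $0$ as $\delta\to0$ and $\Lambda\to\infty$, uniformly for large $k$. The same holds for $L$, with coefficients $c'_{ij}$.

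\medskip\noindent\textbf{Step 3. Passage to the limit.}
Form $\mathcal Q$ as in \eqref{Q} from these coefficients. The selection argument of Section \ref{proofT1}, with Lemma \ref{models}(ii) in place of (i), gives
\begin{equation}\label{key2}
\limsup_{k\to\infty}\ \frac1{\Lambda R}\int_{\Lambda R}^{2\Lambda R}\!\int_J\int_{N\times Q}\theta_\delta(s,u')\,|\mathcal Q|\,dp\,dq\,ds\,d\tau\longrightarrow0
\end{equation}
as $\delta\to0$ and $\Lambda\to\infty$. We have used $\theta_\delta(s,u)=\theta_\delta(s,u')$, which follows from the invariance of $\beta$.

Let $\phi$ be the lower function of $Z$, with domain $D$, and let $x(y)=(y,\phi(y))$. Apply \eqref{char} to $c_{00}$ and $c_{01}$, with a continuous weight in $q$. As $z\to\infty$ and $\tau/z\to\infty$, estimate \eqref{holder} allows us to replace $\omega_\pm(x(y+h/\tau))$ by $\omega_\pm(x(y))$. By Lemma \ref{basic}(i), $|\omega_\pm(x)|^2dq\to\mu_{\pm K(x)}$. So in the interior of $N\times Q$, the measure $\mathcal Q\,dp\,dq$ converges weakly to
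\[
\Theta=\int_D\delta_{\nabla\phi(y)}\otimes\big(\mu_{K(x(y))}-\mu_{-K(x(y))}+\mu_{L(x(y))}-\mu_{-L(x(y))}\big)\,dy .
\]
In \eqref{key2} let first $k\to\infty$, then $\Lambda\to\infty$, and then $\delta\to0$. We get $\fm_{u'}(J)\,d\Theta=0$. Since $u'\notin E$, we have $\fm_{u'}\ne0$. As $J$, $N$ and $Q$ are arbitrary, $\Theta=0$. Up to a positive density, $\Theta$ is the measure of Theorem \ref{T3} on a product of open hemispheres. The coordinates in $E$ and $V$ were arbitrary, so the theorem follows. \qed

\end{document}
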